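\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\BPn}[1]{BP\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Non-algebraic Hodge classes of every chromatic height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a class of codimension less than $p^n+\cdots+p+1$ in the $\BPn{n}$-cohomology of a smooth projective complex variety is algebraic as soon as it is algebraic in the Johnson-Wilson theory $E(n)$. The bound is sharp for every prime $p$ and every $n\ge 1$. For $p=2$, we construct varieties with torsion-free cohomology which satisfy the Hodge conjecture for $E(m)$ exactly when $m\le n$, and we compute the image of their cycle maps in the entire Brown-Peterson tower. Each of these varieties admits a diffeomorphism, preserving Hodge structures and Chern classes, to a variety on which all Hodge classes are algebraic.
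\end{abstract}

\maketitle

\section{Introduction}

An integral Hodge class on a smooth projective complex variety $X$ need not lie in the image of the cycle map
\[
CH^*(X)\to H^{2*}(X;\Z).
\]
The examples of Atiyah and Hirzebruch \cite{ah} have a topological explanation: algebraic classes lift to complex cobordism, and their classes do not (see Totaro \cite{totaro}). The examples of Koll\'ar \cite{kollar,sv} do lift to cobordism. So do the more recent ones of Benoist and Ottem \cite{bo} on threefolds, and those of Engel, de Gaay Fortman and Schreieder \cite{egfs} on abelian varieties.

Quick \cite{quick} asked what can be said about the image of the cycle map for other cohomology theories, in particular for cobordism. Fix a prime $p$ and put $w(n)=p^n+\cdots+p+1$. He constructed classes in $\BPn{n}^{2w(n)+2}(X)$ which are non-algebraic because they do not lift to Brown-Peterson cohomology $BP$. By a theorem of Wilson \cite{wilson2}, this obstruction vanishes in degrees at most $2w(n)$.

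In this paper we study the non-algebraic Hodge classes which do lift to $BP$. They are filtered by chromatic height. We show that every height occurs, and we determine the first codimension in which it can be seen in singular cohomology.

To state the results, let $E$ be one of the theories
\[
BP,\qquad \BPn{m},\qquad E(m)=v_m^{-1}\BPn{m}\qquad (m\ge 0,\ v_0=p).
\]
We say that a class in $E^{2i}(X)$ has \emph{codimension} $i$. Let $A_E(X)\subset E^{2*}(X)$ be the $E^*$-module spanned by the classes $[V\to X]$ of morphisms from smooth projective varieties. Its elements are called \emph{algebraic}. By \cite{lt}, they form the image of the cycle map from the motivic version of $E$. As in \cite{hq}, a \emph{Hodge class} is an element whose Chern-Dold character in $H^*(X;\Q)\otimes E^*$ is an $E^*$-linear combination of rational Hodge classes. The Hodge classes form a module $\Hdg_E(X)$ containing $A_E(X)$, and we set
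\[
Z_E(X)=\Hdg_E(X)/A_E(X).
\]
We say that $X$ satisfies the \emph{Hodge conjecture for $E$} if $Z_E(X)=0$.

For $E(0)=H\Q$, this is the usual Hodge conjecture. For $E(1)$, it is a $p$-local form of the integral Hodge conjecture for topological $K$-theory (see \cite{perry}). The conjecture for $E(m+1)$ implies the one for $E(m)$. The counterexamples in \cite{kollar,bo,egfs} all violate the conjecture for $E(1)$ already, at a suitable prime (see Remark \ref{rem:tower}). Our first result says how much is visible at height $n$.

\begin{thmA}
Let $X$ be a smooth projective complex variety, $n\ge 1$ and $i<w(n)$. A class in $\BPn{n}^{2i}(X)$ is algebraic if and only if its image in $E(n)^{2i}(X)$ is algebraic.
\end{thmA}

Hence, if $X$ satisfies the Hodge conjecture for $E(n)$ and $i<w(n)$, a class in $H^{2i}(X;\Zp)$ is algebraic if and only if it lifts to a Hodge class in $\BPn{n}$. In codimension $w(n)$ a new kind of non-algebraic class appears. We write $I_{n+1}=(p,v_1,\ldots,v_n)\subset BP^*$.

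\begin{thmB}
For every prime $p$ and every $n\ge 1$, there is a smooth projective variety $X$ of dimension $p^{n+1}+n+1$ and a Hodge class $x\in BP^{2w(n)}(X)$ such that, for every $E$ and every $\lambda\in E^*$,
\[
\lambda x\in E^*(X)\ \text{is algebraic}\iff \lambda\in I_{n+1}E^*.
\]
\end{thmB}

Thus $x$ is non-algebraic at every level of the Brown-Peterson tower, including singular cohomology, and it is algebraic in $E(m)$ exactly for $m\le n$. In particular, the bound in Theorem A is sharp. For $p=2$ we can determine all algebraic classes.

\begin{thmC}
Let $p=2$ and $n\ge 1$. There is a product $B$ of $n+2$ elliptic curves and a smooth quadric bundle $X\to B$, with fiber $Q$ of dimension $2w(n)$, with the following properties.
\begin{enumerate}
\item[(a)] For every $E$, the module $Z_E(X)$ is isomorphic to a sum of $2^{n+1}$ shifted copies of $E^*/I_{n+1}E^*$. In particular, $X$ violates the integral Hodge conjecture, and it satisfies the Hodge conjecture for $E(m)$ if and only if $m\le n$.
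\item[(b)] There is a diffeomorphism $X\cong B\times Q$ which preserves Chern classes and the Hodge structures on all cohomology groups. In particular, $H^*(X;\Z)$ is torsion-free. On $B\times Q$, all Hodge classes are algebraic.
\end{enumerate}
\end{thmC}

So the sequence of Hodge conjectures for the theories $E(m)$ does not stabilize, even for varieties with torsion-free cohomology. By (b), no criterion which involves only the underlying manifold, its Chern classes and the Hodge structure on its cohomology can characterize the algebraic classes. The varieties in Theorems B and C are defined over number fields. For odd $p$, we prove the analog of Theorem C(a) only for a direct summand of the cohomology of $X$.

The paper is organized as follows. In Section \ref{sec:op} we show that all unstable operations on even-degree $BP$-cohomology preserve algebraic classes. Wilson's splitting provides an operation which divides by $v_n$, and this gives Theorem A. In Section \ref{sec:norm} we write Rost's norm varieties as twists of a complex variety with an action of $(\Z/p)^{n+2}$. This allows us to form smooth families of norm varieties over a product of elliptic curves. In Section \ref{sec:classes} we show that the classes of the Rost motive of a fiber extend to Hodge classes on the total space. The reason is that they extend to algebraic classes after multiplication by $p$ and also after multiplication by $v_1$, and that $p,v_1$ is a regular sequence.

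We use several ideas of other authors. The induction in Proposition \ref{prop:op} is modeled on Vishik's work on operations in algebraic cobordism \cite{vishik1,vishik2}. Sechin \cite{sechin1,sechin2} used such operations to prove related codimension bounds within the algebraic theories, and Quick \cite{quick2} transferred Wilson's splitting to Hodge filtered cohomology. Over a field, the appearance of $I_{n+1}$ in the cobordism of Rost motives is due to Vishik and Yagita \cite{vy,yagita}, and Sechin and Semenov \cite{ss} deduced that these motives split in Morava $K$-theories of low height. Nonzero unramified symbols on products of elliptic curves go back to Gabber \cite{gabber}. The closest earlier counterexamples are the Severi-Brauer bundles of Hotchkiss \cite{hotchkiss} and of de Jong and Perry \cite{djp}. In contrast to Theorem C, their obstruction is Hodge-theoretic.

\section{Unstable operations and algebraic classes}\label{sec:op}

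The module $A_{BP}(X)$ is spanned by the image of the algebraic cobordism ring $\Omega^*(X)$ of Levine and Morel \cite{lm}. Hence algebraic classes are stable under products, pullbacks and pushforwards. For connected $X$, the degree formula \cite[Theorem 4.4.7]{lm} shows that $A_{BP}(X)$ is spanned by $1$ and the classes $[V\to X]$ with $\dim V<\dim X$.

By an \emph{operation} we mean a natural transformation of set-valued functors on CW complexes. It need not be additive.

\begin{prop}\label{prop:op}
Let $E$ be $BP$ or $\BPn{m}$. On a smooth projective variety, every operation $\theta\colon BP^{2j}(-)\to E^{2i}(-)$ sends algebraic classes to algebraic classes.
\end{prop}

\begin{proof}
Let $W$ be a component of the space which represents $BP$-cohomology in some even degree. By \cite[Theorem 3.3]{wilson1}, the $\Zp$-homology of $W$ is free of finite type and concentrated in even degrees. Therefore $\theta$ lifts to $BP$, and we may assume $E=BP$. The collapse of the Atiyah-Hirzebruch spectral sequence also gives the following.
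\begin{itemize}
\item[($*$)] Let $W'$ be a second such space or $\C\Pro^\infty$, and let $f$ and $g$ be maps from a finite complex to $W$ and $W'$. Then every class pulled back from $BP^*(W\times W')$ along $(f,g)$ is a finite sum of products $f^*\alpha\cdot g^*\alpha'$.
\end{itemize}

Call a class of even degree \emph{good} if all operations with values in even-degree $BP$-cohomology send it to algebraic classes. Constants are good, and so are $BP^*$-multiples of good classes. By ($*$), the sum of two good classes of the same degree is good. We show by induction on $\dim X$ that every algebraic class on a connected $X$ is good. By the degree formula, it suffices to treat $z=[V\to X]$ with $\dim V<\dim X$.

Choose a birational morphism $\sigma\colon X'\to X$, with $X'$ smooth and projective, such that the preimage of the image of $V$ is a divisor with smooth components $\iota_k\colon D_k\to X'$. The pullback of $[V\to X]$ to $\Omega^*(X')$ vanishes away from this divisor. By the localization sequence \cite[Theorem 3.2.7]{lm}, we have
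\[
\sigma^*z=\sum_k\iota_{k*}z_k,\qquad z_k\in A_{BP}(D_k).
\]
Each $z_k$ is good by induction.

We claim that $\iota_{k*}z_k$ is good. Let $f\colon D_k\to W$ classify $z_k$, and let $g\colon D_k\to\C\Pro^\infty$ classify the normal bundle. Let $T$ be the Thom space of the universal line bundle on $W\times\C\Pro^\infty$, with Thom class $u$. The Pontryagin-Thom construction gives a map $c\colon X'\to T$ with
\[
c^*(u\alpha)=\iota_{k*}(f,g)^*\alpha\qquad\text{for all }\alpha\in BP^*(W\times \C\Pro^\infty).
\]
In particular, $\iota_{k*}z_k$ is pulled back from $T$. Every class on $T$ has the form $\lambda+u\alpha$ with $\lambda\in BP^*$. So the value of any operation on $\iota_{k*}z_k$ has the form $\lambda+\iota_{k*}(f,g)^*\alpha$. This class is algebraic by ($*$), because $z_k$ is good and the first Chern class of the normal bundle is algebraic. This proves the claim.

It follows that $\sigma^*z$ is good. Hence $\sigma_*(1)\cdot\theta(z)=\sigma_*\theta(\sigma^*z)$ is algebraic for every $\theta$. Since $1-\sigma_*(1)$ is algebraic and nilpotent, $\sigma_*(1)$ has an algebraic inverse. Thus $\theta(z)$ is algebraic.
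\end{proof}

\begin{proof}[Proof of Theorem A]
A class $x\in\BPn{n}^{2i}(X)$ is algebraic in $E(n)$ if and only if $v_n^kx$ is algebraic for some $k$. Since multiplication by $v_n$ lowers the codimension, it suffices to show that $x$ is algebraic if $v_nx$ is.

Put $j=i-(p^n-1)$. The hypothesis $i<w(n)$ means that $j\le w(n-1)$. By Wilson's splitting theorem \cite[Theorem 5.4]{wilson2}, the map $BP^k(K)\to\BPn{n-1}^k(K)$ is surjective for every CW complex $K$ and every $k\le 2w(n-1)$. Using this for $k=2j-1$ and $k=2j$, we obtain a natural exact sequence
\[
0\to\BPn{n}^{2i}(K)\xrightarrow{v_n}\BPn{n}^{2j}(K)\xrightarrow{\mathrm{red}}\BPn{n-1}^{2j}(K)\to 0.
\]
Taking for $K$ the space which represents the last term, we find an operation $s$ which is a section of $\mathrm{red}$. After subtracting $s(0)$ we may assume $s(0)=0$. The formula
\[
v_n\cdot\theta(z)=z-s(\mathrm{red}\,z)
\]
then defines an operation $\theta\colon\BPn{n}^{2j}(-)\to\BPn{n}^{2i}(-)$ with $\theta(v_nx)=x$.

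If $v_nx$ is algebraic, it is the image of an algebraic class in $BP^{2j}(X)$. We apply Proposition \ref{prop:op} to the composite of $BP\to\BPn{n}$ with $\theta$ and conclude that $x$ is algebraic.
\end{proof}

The next consequence will allow us to compute annihilators exactly.

\begin{cor}\label{cor:free}
Let $x_1,\ldots,x_s\in BP^{2*}(X)$ have distinct codimensions, all less than $w(n+1)$. Assume that $I_{n+1}x_k\subset A_{BP}(X)$ and that the image of $x_k$ in $H^*(X;\Zp)$ is not algebraic, for every $k$. Then, for every $E$, a combination $\sum\lambda_kx_k$ with $\lambda_k\in E^*$ is algebraic if and only if all $\lambda_k$ lie in $I_{n+1}E^*$.
\end{cor}

\begin{proof}
We have to exclude nontrivial homogeneous relations among the $x_k$ in $E^*(X)/A_E(X)$ with coefficients in $E^*/I_{n+1}E^*$.

Let $E=\BPn{m}$. If $m\le n$, the coefficients lie in $\F_p$. A homogeneous relation then involves a single $x_k$, contrary to the hypothesis. If $m>n$, the coefficients lie in $\F_p[v_{n+1},\ldots,v_m]$. Divide them by the largest power of $v_m$ which divides them all. The resulting combination has codimension less than $w(n+1)\le w(m)$, so it is still algebraic by Theorem A. Its reduction modulo $v_m$ is a nontrivial relation for $\BPn{m-1}$, which is impossible by induction.

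Finally, a nontrivial relation for $BP$ or for $E(m)$ gives one for some $\BPn{m}$.
\end{proof}

\begin{cor}\label{cor:bir}
For $n\ge 1$, the group
\[
T_n(X)=\frac{\{x\in\BPn{n}^{2w(n)}(X) : x\text{ is algebraic in }E(n)\}}{\text{algebraic classes}}
\]
is a stable birational invariant of the smooth projective variety $X$.
\end{cor}

\begin{proof}
The blow-up formula and the projective bundle formula are isomorphisms of Chow motives. They lift to isomorphisms of cobordism motives by \cite[\S 2]{vy}. So blowing up a smooth center, or taking the product with $\Pro^1$, adds to $\BPn{n}^{2*}(X)/A_{\BPn{n}}(X)$ the corresponding modules of other varieties, with codimensions raised by at least one. By Theorem A, these summands have no $v_n$-power torsion in codimension $w(n)$. The assertion follows from weak factorization \cite{akmw}.
\end{proof}

Theorem B shows that none of the invariants $T_n$ vanishes identically.

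We will also need a projector onto the Hodge classes. A polarizable rational Hodge structure is, in a unique way, the direct sum of its space of Hodge classes and a substructure without Hodge classes. Let $P$ be the projection to the first summand. It commutes with morphisms of Hodge structures. We extend it $E^*$-linearly to
\[
E^*(X)\otimes\Q=H^*(X;\Q)\otimes E^*.
\]
Then $P$ commutes with pullbacks, with multiplication by Hodge classes and, by the Riemann-Roch formula, with pushforwards.

\begin{remark}\label{rem:tower}
The module $\Hdg_{BP}(X)$ is the kernel of $1-P\colon BP^*(X)\to BP^*(X)\otimes\Q$, and this map commutes with stable operations. Landweber's exact functor theorem \cite{landweber} therefore gives $Z_{E(m)}(X)=E(m)^*\otimes_{BP^*}Z_{BP}(X)$. The module $Z_{BP}(X)$ is finitely presented, since $BP^*$ is coherent and $A_{BP}(X)$ is generated in non-negative degrees. So it has a finite Landweber filtration with quotients $BP^*/I_k$, and $Z_{E(m)}(X)$ vanishes if and only if all the indices $k$ exceed $m$. Hence the Hodge conjecture for $E(m+1)$ implies the one for $E(m)$.

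On a threefold or an abelian variety, every Hodge class in $H^4(X;\Zp)$ lifts to a Hodge class in $BP^4(X)$. If the class is not algebraic, then its lift is not algebraic in $E(1)$, by Theorem A and the inequality $2<w(1)$. This applies to the examples in \cite{kollar,bo,egfs}.
\end{remark}

\section{Norm varieties and elementary abelian $p$-groups}\label{sec:norm}

From now on we fix $n\ge1$ and put
\[
r=n+2,\qquad G=\mu_p^r,\qquad b=w(n),\qquad d=(p-1)b=p^{n+1}-1.
\]
Let $K$ be a field containing $\C$, and let $a=(a_1,\ldots,a_r)\in(K^\times)^r$. The equations $u_i^p=a_i$ define a $G$-torsor over $K$. If $Y$ is a smooth connected projective complex $G$-variety, we write $Y_a$ for its twist by this torsor. We write $\{a\}$ for the symbol $\{a_1,\ldots,a_r\}$ in $K^M_r(K)/p\cong H^r(K,\mu_p^{\otimes r})$ (see \cite{voevodsky}).

We say that $Y$ \emph{detects symbols} if, for all $K$ and $a$,
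\[
Y_a\text{ has a zero-cycle of degree prime to }p\iff\{a\}=0.
\]
In this case each $Y_a$ is a $p$-generic splitting variety of $\{a\}$ in the sense of \cite[\S4]{km}. If moreover $\dim Y=d$, then $Y_a$ is a \emph{norm variety}.

\subsection{Varieties which detect symbols}

Assume first that $p=2$. We use coordinates $u_S$ indexed by the subsets $S\subset\{1,\ldots,r\}$, and we let $(g_i)\in G$ act on $u_S$ by the sign $\prod_{i\in S}g_i$. Let
\[
Q=\Bigl\{\sum_Su_S^2=0\Bigr\}\subset\Pro^{2^r-1}.
\]
This quadric has dimension $2b$, and $Q_a$ is the Pfister quadric of $\{a\}$. Let $Y\subset Q$ be the subquadric on which $u_S=0$ for all $S\supsetneq\{r\}$. It has dimension $d$, and $Y_a$ is defined by a Pfister neighbor. A Pfister form and each of its neighbors are isotropic exactly when the symbol vanishes. By Springer's theorem, both $Q$ and $Y$ detect symbols (see \cite{ekm}).

\begin{lemma}\label{lem:Y}
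For every prime $p$, there is a $G$-variety $Y$ of dimension $d$, defined over $\bar\Q$, which detects symbols.
\end{lemma}

\begin{proof}
It remains to treat odd $p$. We recall Rost's construction from \cite[\S2]{sj} and \cite[\S5]{km}. For a smooth variety $Y'$, consider the variety of unordered $p$-tuples of distinct points of $Y'$. It carries a vector bundle whose fiber over a tuple is the algebra of functions on the tuple. Let $Y'[t]$ be the hypersurface of elements of norm $t$ in this bundle. The standard norm variety of a nonzero symbol $\{t_1,\ldots,t_r\}$ is defined inductively. One starts with the Severi-Brauer variety $N_2$ of $\{t_1,t_2\}$ and takes for $N_j$ a smooth projective compactification of $N_{j-1}[t_j]$. Then $N_r$ is a geometrically irreducible $p$-generic splitting variety of dimension $d$.

We now repeat this construction over $\bar\Q$ with a group action. Let $Y_2=\Pro^{p-1}$. The two generators of $\mu_p^2$ act by the cyclic permutation of the coordinates and by $\mathrm{diag}(1,\zeta,\ldots,\zeta^{p-1})$, where $\zeta$ is a primitive $p$th root of unity. The twists of $Y_2$ are the Severi-Brauer varieties of symbol algebras. Given $Y_{j-1}$, the group $\mu_p^{j-1}$ acts on $Y_{j-1}[1]$ by functoriality. We let a further factor $\mu_p$ act by $v\mapsto g^{-1}v$. Let $Y_j$ be an equivariant smooth projective compactification of $Y_{j-1}[1]$. If $u^p=t_j$, the map $v\mapsto uv$ identifies the twist of $Y_{j-1}[1]$ by the last factor with $Y_{j-1}[t_j]$. So, for $Y=Y_r$, the twist $Y_t$ over $\C(t_1,\ldots,t_r)$ is a standard norm variety of $\{t\}$.

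Let now $K$ and $a$ be arbitrary. We embed $\C(t_1,\ldots,t_r)$ in $L=K(s_1,\ldots,s_r)$ by $t_i\mapsto a_is_i^p$. Over $L$ we have $Y_t\cong Y_a$ and $\{t\}=\{a\}$. Hence the required equivalence holds over $L$. Neither side of it is affected by a purely transcendental extension, so it holds over $K$.
\end{proof}

We will use the following results of Rost, Voevodsky, and Karpenko and Merkurjev. Let $N$ be a norm variety of a nonzero symbol of length $r$ over a field $F\supset\C$. Chow groups are taken with coefficients in $\Zp$.
\begin{enumerate}
\item[(R1)] There is an idempotent $\rho\in CH^d(N\times N)$ such that the motive $R=(N,\rho)$ becomes isomorphic to $\bigoplus_{k=0}^{p-1}\Zp(kb)$ over every field which splits the symbol (\cite{voevodsky}, \cite[\S4]{km}).
\item[(R2)] For $1\le k\le p-1$, the image of $CH^{kb}(R)\to CH^{kb}(R_{\bar F})=\Zp$ is $p\Zp$ (\cite[Theorem RM.10]{km}).
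\item[(R3)] For $1\le j\le n$, there is a morphism $V_j\to N$ from a $\nu_j$-variety (\cite[Theorem 1.21]{sj}). This means that $V_j$ is smooth and projective of dimension $p^j-1$, and that its characteristic number $s_{p^j-1}$ is not divisible by $p^2$.
\end{enumerate}
The class of a complex $\nu_j$-variety in $BP^*$ is a unit multiple of $v_j$ modulo $I_j$.

\subsection{A nonzero symbol on a product of elliptic curves}

The next lemma is a version of Gabber's result \cite{gabber} over number fields.

\begin{lemma}\label{lem:base}
There are elliptic curves $C_1,\ldots,C_r$ and isogenies $\tilde C_i\to C_i$ with kernel $\mu_p$, all defined over $\bar\Q$, with the following properties. Put $B=\prod C_i$ and $F=\C(B)$, and write $\C(\tilde C_i)=\C(C_i)(a_i^{1/p})$.
\begin{enumerate}
\item[(a)] The symbol $\{a_1,\ldots,a_r\}$ is nonzero over $F$.
\item[(b)] The rational Hodge classes on $B$ are spanned by the classes of the subvarieties $B_S=\{(c_i): c_i=0\text{ for }i\in S\}$, where $S\subset\{1,\ldots,r\}$.
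\end{enumerate}
\end{lemma}

\begin{proof}
Choose distinct primes $\ell,\ell_1,\ldots,\ell_r$ with $\ell\ne p$, and let $C_i$ have $j$-invariant $1/(\ell\ell_i)$. These curves have no complex multiplication. They are pairwise non-isogenous, since their sets of primes of potentially multiplicative reduction differ. By \cite{imai}, the Hodge group of $B$ is $SL_2^r$, which gives (b).

Fix a field isomorphism $\C\cong\C_\ell$. Then $C_i$ is a Tate curve $\Gm/q_i^{\Z}$. Choose a $p$th root $\tilde q_i$ of $q_i$, and let $\tilde C_i=\Gm/\tilde q_i^{\Z}\to C_i$ be induced by the $p$th power map. Its pullback along $\Gm\to C_i$ is the Kummer covering. So $a_i$ may be chosen to agree with the coordinate $z_i$ of $\Gm$ up to the $p$th power of a meromorphic function.

Let $\mathcal K$ be the completion of $\C_\ell(z_1,\ldots,z_r)$ for the Gauss norm. Rational functions on $B$ are quotients of convergent Laurent series in the $z_i$, so $F\subset\mathcal K$. Over $\mathcal K$, the symbol becomes $\{z_1,\ldots,z_r\}$. The value group of $\mathcal K$ is divisible, so the inertia subgroup of its absolute Galois group is a pro-$\ell$ group. Hence $\mathcal K$ has the same mod $p$ Galois cohomology as its residue field $\bar\F_\ell(z_1,\ldots,z_r)$. There the symbol is nonzero, as one sees by taking iterated residues.
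\end{proof}

Since $B$ is stably a wedge of spheres, the Chern-Dold character identifies $E^*(B)$ with $H^*(B;\Z)\otimes E^*$. It sends
\[
\omega_S=[B_S\to B]
\]
to the cohomology class of $B_S$. By (b), the projector $P$ fixes the classes $\omega_S$ and kills every K\"unneth component which has a factor $H^1(C_i)$. Therefore
\begin{equation}\label{eq:PB}
P\bigl(E^*(B)\bigr)=\Hdg_E(B)=\bigoplus_SE^*\omega_S\ \subset\ E^*(B).
\end{equation}

\section{Non-algebraic classes of height $n+1$}\label{sec:classes}

Let $\tilde B=\prod\tilde C_i$. For a $G$-variety $Y$ which detects symbols, we form the smooth projective family
\[
\pi\colon X=(\tilde B\times Y)/G\to B.
\]
Its generic fiber is $N=Y_a$. By Lemma \ref{lem:base}, every zero-cycle on $N$ has degree divisible by $p$. We treat two cases together.
\begin{enumerate}
\item[(I)] $Y$ is the variety of Lemma \ref{lem:Y}, and $\rho$ is the idempotent of (R1).
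\item[(II)] $p=2$, $Y=Q$, and $\rho$ is the diagonal of $N$.
\end{enumerate}
In both cases, the motive $(N,\rho)$ becomes a sum of Tate motives over $F(N)$. In case (II), this holds because an isotropic Pfister form is hyperbolic.

Put $D=\dim Y$ and $X_S=\pi^{-1}(B_S)$. We identify $Y$ with the fiber over $0$, which lies in every $X_S$, and we write $\bar z$ for the restriction of a class $z$ to $Y$. Let $[y]$ be the class of a point; it generates $BP^{2D}(Y)=\Zp$. The assertions about fibers made below are invariant under parallel transport. So they can be checked on a general fiber, where we may use identities between cycles on the geometric generic fiber.

By a \emph{correspondence} we mean an algebraic class in $BP^{2*}(X\times_BX)$. Correspondences form a ring under composition. They act $BP^*(B)$-linearly on $E^*(X)$ and on each $E^*(X_S)$, compatibly with restriction and pushforward. They preserve algebraic classes and commute with $P$.

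An idempotent correspondence $e$ of codimension $D$ acts on the Atiyah-Hirzebruch spectral sequences of the $X_S$. Since the differentials take torsion values, we have:
\begin{itemize}
\item[($**$)] If $eH^*(X_S;\Zp)$ is torsion-free, then all its elements lift to $eBP^*(X_S)$, and lifts of a homogeneous basis form an $E^*$-basis of $eE^*(X_S)$ for every $E$.
\end{itemize}
This includes the extreme cases $X_S=X$ and $X_S=Y$.

\begin{lemma}\label{lem:e}
There is an idempotent correspondence $e$ which acts as $\rho$ on the $\Zp$-cohomology of a general fiber. The $BP^*$-module $\bar M=eBP^*(Y)$ is free, and each of its elements has the form $\phi[y]$ for a correspondence $\phi=e\phi$.
\end{lemma}

\begin{proof}
Extend $\rho$ to a cycle on $X\times_BX$ and resolve its components. This gives a correspondence $e_0$ whose image under the ring homomorphism
\[
BP^{2D}(X\times_BX)\to BP^{2D}(Y\times Y)\to H^{2D}(Y\times Y;\Zp)
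\]
is idempotent.

We check that both arrows have nilpotent kernel. A composite of $k$ classes is the pushforward of a $k$-fold cup product on the $(k+1)$-fold fiber product. A class in the first kernel vanishes over every contractible open subset of $B$. So the cup product vanishes as soon as $B$ is covered by $k$ such subsets. A class in the second kernel has skeletal filtration at least $2D+1$. So the cup product on $Y^{k+1}$ vanishes as soon as $k(2D+1)>2D(k+1)$. It follows that $e_0^2-e_0$ is nilpotent. Hence a suitable integral polynomial in $e_0$ is an idempotent $e$ with the same image as $e_0$.

Over $F(N)$ we can write $\rho=\sum\beta_k\times\alpha_k$ with $\deg(\alpha_k\beta_l)=\delta_{kl}$. Thus the classes obtained by specializing the $\alpha_k$ at a general point $y\in X$ form a basis of the image of $e$ in the $\Zp$-cohomology of the fiber through $y$. Now $N_{F(N)}$ is the generic fiber of the first projection $X\times_BX\to X$. Extend $\alpha_k$ to $X\times_BX$, lift it to a correspondence, and compose with $e$. We obtain correspondences $\phi_k=e\phi_k$ such that the $\phi_k[y]$ lift this basis. By ($**$), they form a basis of $\bar M$.
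\end{proof}

Part (a) of the next lemma is the piece of the computations of \cite{vy,yagita} which we need. We include a direct proof.

\begin{lemma}\label{lem:point}
\textup{(a)} For $\lambda\in I_{n+1}$, the class $\lambda[y]$ is the restriction of an algebraic class on $X$.

\textup{(b)} For $S\neq\emptyset$, the class $[y]$ is the restriction of an algebraic class on $X_S$.
\end{lemma}

\begin{proof}
For $i\in S$, the covering $\tilde C_i\to C_i$ becomes trivial over $B_S$. So the symbol of the torsor $\tilde B\to B$ vanishes at the generic point of $B_S$. Since $Y$ detects symbols, the generic fiber of $X_S\to B_S$ has a zero-cycle of degree prime to $p$. This proves (b).

The elements $\lambda$ for which the conclusion of (a) holds form an ideal $J$. It contains $p$, because the symbol vanishes over $F(a_1^{1/p})$. Case (II) follows from case (I) by pushing forward along the inclusion of the two quadric bundles. So assume we are in case (I), and let $1\le j\le n$.

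Spreading out the morphism in (R3), we find an algebraic class $z$ on $X$ whose restriction to a general fiber is $[f\colon V\to Y]$, with $V$ a complex $\nu_j$-variety. The module $\bar M$ has a basis in codimensions $0,b,\ldots,d$, whose last element may be taken to be $[y]$. Since $\dim V=p^j-1<b$, we must have $e\bar z=\mu[y]$ for some $\mu\in BP^*$. Then $\mu\in J$.

Let $e^t$ be the transpose of $e$. By the degree formula and the equality $e[y]=[y]$, we can write
\[
e^t(1)=1+\sum_l\lambda_l[W_l\to X],
\]
where the $\lambda_l$ have negative degree and the $[W_l\to X]$ have positive codimension. Pushing $e\bar z$ forward to a point gives
\[
\mu=\int_Vf^*e^t(1)=[V]+\sum_l\lambda_l\int_Vf^*[W_l\to X].
\]
If the codimension of $W_l$ is less than $\dim V$, the $l$th term is decomposable and so lies in $I_j$. If it equals $\dim V$, the integral is the degree of a zero-cycle on $N$ and so is divisible by $p$. If it exceeds $\dim V$, the integral is zero. Therefore $\mu$ is a unit multiple of $v_j$ modulo $I_j$. By induction on $j$ we get $I_{n+1}\subset J$.
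\end{proof}

We now extend the classes of $\bar M$ to Hodge classes on $X$. Put $M=eBP^*(X)$.

\begin{prop}\label{prop:hodge}
Every element of $\bar M$ is the restriction of a Hodge class in $M$. Let $x_k\in M$ be homogeneous Hodge classes whose restrictions form a basis of $\bar M$.
\begin{enumerate}
\item[(a)] For every $E$, the $x_k$ form a basis of $eE^*(X)$ over $E^*(B)$, and the classes $\omega_Sx_k$ form an $E^*$-basis of $e\Hdg_E(X)$.
\item[(b)] The classes $\omega_Sx_k$ with $S\ne\emptyset$ and the classes $\lambda x_k$ with $\lambda\in I_{n+1}$ are algebraic.
\end{enumerate}
\end{prop}

\begin{proof}
Fix a homogeneous basis $\bar x_k=\phi_k[y]$ of $\bar M$ as in Lemma \ref{lem:e}. Applying $\phi_k$ to the classes of Lemma \ref{lem:point}(a), we see that
\begin{equation}\label{eq:ext}
\lambda\bar x_k\text{ is the restriction of an algebraic class in }M\text{ for all }\lambda\in I_{n+1}.
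\end{equation}

We first use \eqref{eq:ext} for $\lambda=p$. The idempotent $e$ acts on the Leray spectral sequence of $X_S\to B_S$ with coefficients in $\Zp$. The local system cut out by $e$ is torsion-free and rationally generated by global classes, so it is constant. The corresponding part of the $E_2$-term is therefore the torsion-free group $H^*(B_S;\Z)\otimes eH^*(Y;\Zp)$. The differentials are $H^*(B_S;\Z)$-linear and kill the classes $p\bar x_k$, so they vanish. By ($**$), the restriction map $M\to\bar M$ is surjective, and any homogeneous lifts of the $\bar x_k$ form a basis of $eE^*(X_S)$ over $E^*(B_S)$. In particular, $M$ is a free $BP^*$-module.

Next we claim that the projector $P$ of $M\otimes\Q$ preserves $M$. Here we use \eqref{eq:ext} for $\lambda=v_1$, which is allowed because $n\ge1$. Choose algebraic classes $z_k\in M$ with $\bar z_k=v_1\bar x_k$. The kernel of $BP^*(B)\to BP^*$ is nilpotent, so the $z_k$ form a basis of $M[v_1^{-1}]$ over $BP^*(B)[v_1^{-1}]$. Given $u\in M$, we can therefore write $v_1^su=\sum c_kz_k$ for some $s\ge0$ and $c_k\in BP^*(B)$. By \eqref{eq:PB},
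\[
v_1^sP(u)=\sum_kP(c_k)z_k\in M.
\]
Since $M$ is free, multiplication by $v_1$ is injective on $(M\otimes\Q)/M$. Hence $P(u)\in M$, as claimed.

All elements of $\bar M$ are algebraic on $Y$, and $\bar M$ is torsion-free. So $u$ and the Hodge class $P(u)$ have the same restriction to $Y$. This proves the first assertion. If the lifts $x_k$ are Hodge classes, then $P(\sum c_kx_k)=\sum P(c_k)x_k$, and (a) follows from \eqref{eq:PB}.

We show that $\omega_Sx_k$ is algebraic for $S\neq\emptyset$ by descending induction on $S$. By Lemma \ref{lem:point}(b), followed by $\phi_k$, there is an algebraic class in $eBP^*(X_S)$ which restricts to $\bar x_k$. It has the form $\sum_lc_lx_l$, where $c_l\in BP^*(B_S)$ restricts to $\delta_{kl}$ at $0$. Its pushforward to $X$ is algebraic, hence a Hodge class. By (a) and the projection formula, this pushforward is the sum of $\omega_Sx_k$ and a combination of classes $\omega_{S'}x_l$ with $S'\supsetneq S$. This completes the induction.

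Finally, let $\lambda\in I_{n+1}$. By \eqref{eq:ext}, the class $\lambda x_k$ differs from an algebraic class by a Hodge class in $M$ which restricts to zero. Such a class is a combination of the $\omega_Sx_l$ with $S\ne\emptyset$. So $\lambda x_k$ is algebraic.
\end{proof}

We can now prove the main results. Theorem B follows from the next statement by taking $x=x_1$. Note that $\dim X=d+r=p^{n+1}+n+1$.

\begin{theorem}\label{thm:B}
In case \textup{(I)}, there are Hodge classes $x_k\in BP^{2kw(n)}(X)$, $1\le k\le p-1$, such that for every $E$
\[
eZ_E(X)=\bigoplus_{k=1}^{p-1}(E^*/I_{n+1}E^*)\,x_k.
\]
The image of $x_k$ in $H^*(X;\Zp)$ is not algebraic, even modulo torsion.
\end{theorem}

\begin{proof}
By (R1) and Proposition \ref{prop:hodge}, we can choose Hodge classes $x_0,\ldots,x_{p-1}\in M$, with $x_k$ of codimension $kb$, which restrict to a basis of $\bar M$. We may take for $x_0$ the algebraic class $e(1)$. By the same proposition, $eZ_E(X)$ is generated by $x_1,\ldots,x_{p-1}$ and is killed by $I_{n+1}$.

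Suppose that, for some $k\ge 1$, the image of $x_k$ in $H^*(X;\Zp)$ agrees modulo torsion with the class of a cycle $z$. Restrict to a general fiber and apply $\rho$. Since $eH^*(Y;\Zp)$ is torsion-free, we find that $\rho(z|_N)\in CH^{kb}(R)$ maps to a generator of $CH^{kb}(R_{\bar F})$. This contradicts (R2), and the last assertion follows.

Since $kb\le d<w(n+1)$, Corollary \ref{cor:free} shows that there are no further relations.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $X$ be the variety of case (II). Here $e$ is the identity.

(a) The action of $G$ on $Q$ is linear, so $\mathcal O_Q(1)$ extends to a line bundle on $X$. Let $h\in BP^2(X)$ be its first Chern class. Let $\Pi\subset Q$ be a linear subspace of dimension $b$. By Proposition \ref{prop:hodge}, there is a Hodge class $x\in BP^{2b}(X)$ which restricts to $[\Pi\to Q]$. The classes $h^i$ and $h^ix$, for $0\le i\le b$, restrict to a basis of $BP^*(Q)$. Hence $Z_E(X)$ is generated by the $h^ix$ and is killed by $I_{n+1}$.

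The class $h^bx$ restricts to $[y]$, whereas every zero-cycle on $N$ has even degree. So none of the $h^ix$ is algebraic in $H^*(X;\Z_{(2)})$. Their codimensions are at most $2b<w(n+1)$. By Corollary \ref{cor:free},
\[
Z_E(X)=\bigoplus_{i=0}^{b}(E^*/I_{n+1}E^*)\,h^ix.
\]
We have $b+1=2^{n+1}$, and $E(m)^*/I_{n+1}E(m)^*$ vanishes exactly for $m\le n$.

(b) Let $L_i$ be the real line bundle on $B$ associated with the double covering $\tilde C_i\to C_i$. As a smooth manifold, $X$ is the bundle of isotropic lines in the complexification of the Euclidean vector bundle
\[
U=\bigotimes_{i=1}^r(1\oplus L_i).
\]
Each $L_i$ is the pullback of the M\"obius bundle along a map $C_i\to S^1$. So $U$ is pulled back from a bundle on $(S^1)^r$ whose class in real $K$-theory is $\prod(2+\eta_i)$, where $\eta_i$ comes from $\widetilde{KO}(S^1)=\Z/2$. Since $2\eta_i=0$, this class equals $2^r+\eta_1\cdots\eta_r$. We have $r\ge3$, and $\eta_1\eta_2\eta_3$ is pulled back from $\widetilde{KO}(S^3)=0$. Thus the bundle on $(S^1)^r$ is stably trivial. Its rank exceeds $r$, so it is trivial.

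An orthonormal trivialization of $U$ gives a diffeomorphism $\psi\colon X\to B\times Q$ over $B$ which is holomorphic on the fibers. It identifies the vertical tangent bundles as complex vector bundles. Therefore it preserves Chern classes.

We may choose $\psi$ to be the identity over $0$. The composite $\tilde B\times Q\to X\to B\times Q\to Q$ then has the form $(c,q)\mapsto\gamma(c)q$ for a smooth map $\gamma\colon\tilde B\to SO(2^r)$. The quadric $Q$ is the Grassmannian of oriented planes in $\mathbb R^{2^r}$. Its rational cohomology ring is generated by the Euler classes of the two tautological bundles. These bundles are $SO(2^r)$-equivariant, so their pullbacks along the composite are isomorphic to their pullbacks along the projection. Hence the map
\[
H^*(B\times Q;\Q)\xrightarrow{\psi^*}H^*(X;\Q)\hookrightarrow H^*(\tilde B\times Q;\Q)
\]
is induced by the morphism of varieties $\tilde B\times Q\to B\times Q$. It follows that $\psi^*$ is an isomorphism of Hodge structures.

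Finally, $Q$ is cellular. By \eqref{eq:PB}, all Hodge classes on $B\times Q$ are algebraic for every $E$, and the same argument applies to integral cohomology.
\end{proof}

\begin{remark}
The varieties of Theorem C satisfy the integral Hodge conjecture for topological $K$-theory, without localization. Indeed, for $r\ge3$ the Stiefel-Whitney classes $w_1$ and $w_2$ of the real regular representation of $G$ vanish. So the action of $G$ on $Q$ lifts to the spin group. The group $K^0(Q)$ has a basis consisting of line bundles and the two spinor bundles \cite{swan}. These bundles are equivariant and therefore extend to $X$. They form a basis of $K^*(X)$ over $K^*(B)$, and the Hodge classes in $K^*(B)$ are spanned by the structure sheaves of the $B_S$.
\end{remark}

\begin{remark}
Embed a variety $X$ from Theorem C in a projective space, with codimension at least two, and blow it up. By the blow-up formula, the module $Z_E$ of the result is a sum of shifted copies of $Z_E(X)$. So there are also rational, and in particular simply connected, varieties with torsion-free cohomology which satisfy the Hodge conjecture for $E(m)$ at the prime $2$ exactly when $m\le n$.
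\end{remark}

\begin{remark}
For odd $p$, we do not control the summand $(1-e)Z_E(X)$ in Theorem \ref{thm:B}, and it may contain classes of lower height. To remove it by our method, one would need a $G$-variety which detects symbols and whose twists have split motives over their own function fields, as Pfister quadrics do. We do not know whether such varieties exist for all $p$ and $n$.
\end{remark}

\end{document}
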